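\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mp}{\mathcal M_{\mathbf p}}
\newcommand{\hM}{\widehat{\mathcal M}_{\mathbf p}}
\newcommand{\bp}{\mathbf p}
\newcommand{\gH}{g_{L^2}}
\newcommand{\gsf}{g_{\mathrm{sf}}}
\newcommand{\musf}{\mu_{\mathrm{sf}}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\bF}{\mathbf F}
\newcommand{\tS}{\widetilde S}
\newcommand{\Zo}{Z_{\mathrm{odd}}}
\newcommand{\loo}{\ell_{\mathrm{oo}}}
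\newcommand{\loe}{\ell_{\mathrm{oe}}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The first instanton correction to the Hitchin metric]{The $\mathrm{SL}_2(\mathbb C)$-Hitchin metric on closed strata: the optimal decay rate and the first instanton correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the leading term of the difference between the $\mathrm{SL}_2(\mathbb C)$-Hitchin metric and the semi-flat metric along a ray $(\mathcal E,t\varphi)$. We do this on the regular locus, on Hitchin's subintegrable systems and on all closed strata of the singular fibers, with no genericity assumption. The difference is $O(t^{-1/2}e^{-4Mt})$, where $M$ is an explicit length in the flat metric of the quadratic differential, and this order is attained. On the regular locus we obtain the decay rate and the one-instanton term predicted by Gaiotto, Moore and Neitzke, with an error of two-instanton size. On the singular locus a further term appears, caused by diffraction at the zeros of even order. This sharpens the exponential convergence theorems of He, Horn and Li.
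\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$. The moduli space $\MM$ of stable $\mathrm{SL}_2(\mathbb C)$-Higgs bundles on $\Sigma$ carries Hitchin's hyperk\"ahler metric $\gH$ \cite{Hit87}. Over the quadratic differentials with simple zeros, the Hitchin map $(\mathcal E,\varphi)\mapsto q=-\det\varphi$ is a torus fibration. This regular locus has a second, explicit hyperk\"ahler metric, the semi-flat metric $\gsf$ \cite{Freed}. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} proposed that the two differ by a series of instanton corrections, indexed by geodesics of the flat metric $|q|$.

Parts of the singular locus also have a semi-flat metric. For a partition $\bp$ of $4g-4$, let $\Mp$ consist of the Higgs bundles such that the zeros of $q$ have orders $\bp$ and $\varphi$ vanishes along $\lfloor\operatorname{div}(q)/2\rfloor$. It is the union of the closed strata of the corresponding Hitchin fibers, denoted $\MM_{\bp,V_{\max}}$ in \cite{HHL}. For $\bp=(1,\dots,1)$ it is the regular locus. If $\bp$ has $d$ twos and otherwise ones, it is Hitchin's subintegrable system $\MM^d$ \cite{Hit19,Hit21}. He, Horn and Li \cite{HHL} defined $\gsf$ on $\Mp$ and proved that $\gH-\gsf=O(e^{-\ep t})$ along a ray $(\mathcal E,t\varphi)$, for an unspecified $\ep>0$. They assume that $\bp$ has an odd part, and that the ray is generic when $\bp$ has at most $2g-2$ parts.

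In this paper we find the exponent and the leading term. For $x=(\mathcal E,\varphi)$ we write $tx=(\mathcal E,t\varphi)$. Hermitian forms at $tx$ are measured with respect to $\gsf$. For a real function $f$, we write $\ddb f$ for the Hermitian form whose value on the velocity of a holomorphic disc $b\mapsto x(b)$ is $\partial_b\partial_{\bar b}f(x(b))$.

\subsection{The decay rate problem on the regular locus}
A saddle connection $\gamma$ is a geodesic segment of $|q|$ which joins two zeros, possibly equal, and has no zero in its interior. Let $\ell_\gamma$ be its length. On the regular locus let $M$ be the smallest such length.

\begin{question}[{\cite{GMN1,GMN2}; see \cite[\S1.1]{DN}}]\label{q:rate}
Is $\gH-\gsf=O(e^{-4at})$ at $tx$ for every $a<M$? Is the leading term given by the saddle connections?
\end{question}

Polynomial decay was proved by Mazzeo, Swoboda, Weiss and Witt \cite{MSWW2}, and exponential decay by Fredrickson \cite{Fre} and Mochizuki \cite{Moc1}. Dumas and Neitzke \cite{DN} reached every $a<M/2$ on the Hitchin section. The strongest result we know on closed surfaces is Mochizuki's \cite{Moc2}. It gives $a<M/2$ on the whole regular locus, and $a<M$ for Higgs bundles with a non-degenerate symmetric pairing. In general it gives $a<M$ only after subtracting an auxiliary Hermitian form, whose decay at that rate is left open. For parabolic Higgs bundles, the predicted rate is known on the four-punctured sphere \cite{FMSW}, and the twistorial construction of \cite{GMN2} is studied in \cite{Holdt}.

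A saddle connection lifts to a closed curve on the spectral curve. Let $Z_\gamma$ be the period of $\sqrt q$ over this curve, so that $|Z_\gamma|=2t\ell_\gamma$ at $tx$. Let $\theta_\gamma$ be the holonomy angle of the spectral line bundle along it, normalized to vanish on the Hitchin section (Section \ref{ss:flat}). We answer both parts of Question \ref{q:rate}.

\begin{theorem}\label{thm:regular}
Let $x$ lie in the regular locus, and let $\Gamma$ be the finite set of unoriented saddle connections of $q$ of length less than $2M$. For every $\ep>0$, at the point $tx$,
\[
\gH-\gsf=-\frac4\pi\sum_{\gamma\in\Gamma}\ddb\big(K_0(2|Z_\gamma|)\cos\theta_\gamma\big)+O\big(e^{-(8M-\ep)t}\big).
\]
The difference is $O(t^{-1/2}e^{-4Mt})$, and it has exactly this order for $x$ in an open dense subset of each regular fiber.
\end{theorem}

Here $K_0$ is the modified Bessel function. On the Hitchin section the main term is $-\frac4\pi\sum_\gamma K_0(2|Z_\gamma|)\,|dZ_\gamma|^2$.

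\subsection{The hyperk\"ahler metric on the closed strata}
On the singular locus the relevant length is no longer that of the shortest saddle connection. Let $\loo$ be the least length of a saddle connection with both ends at zeros of odd order. Let $\loe$ be the least length of one from a zero of odd order to a zero of even order. A minimum over the empty set is $\infty$. We define the \emph{threshold}
\begin{equation}\label{eq:M}
M=M(q)=\min\{\loo,\,2\loe\}.
\end{equation}

\begin{theorem}\label{thm:rate}
Suppose that $\bp$ has an odd part. For every $x\in\Mp$, and in particular for every $x\in\MM^d$ with $d<2g-2$,
\[
(\gH-\gsf)|_{tx}=O\big(t^{-1/2}e^{-4Mt}\big)\qquad(t\to\infty).
\]
Moreover, the following hold.
\begin{enumerate}
\item[(i)] Suppose that $\loo<2\loe$ and that the number of odd zeros is not $2$. Then the difference has order exactly $t^{-1/2}e^{-4Mt}$ for $x$ in an open dense subset of the fiber of $\Mp$ over $q$.
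\item[(ii)] Suppose that $2\loe<\loo$ and that no even zero is joined to the odd zeros by two saddle connections of length $\loe$. Then the difference has order exactly $t^{-1}e^{-4Mt}$ for every $x$ in that fiber.
\end{enumerate}
\end{theorem}

Both theorems follow from the expansion of a single function. For a zero $p$ of odd order $m_p$ put
\[
c_p=\frac2\pi\sin\frac{\pi}{2(m_p+2)},
\]
so that $c_p=1/\pi$ at a simple zero.

\begin{theorem}\label{thm:potential}
Suppose that $\bp$ has an odd part. There is a smooth function $\cK$ on $\Mp$ such that $\gH-\gsf=\ddb\cK$. Fix $x_0\in\Mp$ with threshold $M$, and fix $j\in\mathbb N$. The following expansions hold in $C^j$ for $x$ in a neighborhood of $x_0$.
\begin{enumerate}
\item[(a)] Suppose that all parts of $\bp$ are odd. Let $\Gamma$ be the set of unoriented saddle connections of length less than $2M$ at $x_0$, and write $p,p'$ for the ends of $\gamma\in\Gamma$. For every $\ep>0$, on a neighborhood depending on $\ep$,
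\[
\cK(tx)=-4\pi\sum_{\gamma\in\Gamma}c_pc_{p'}K_0(4t\ell_\gamma)\cos\theta_\gamma+O\big(e^{-(8M-\ep)t}\big).
\]
\item[(b)] In general there is $\delta>0$ such that $\cK(tx)=\cK_1(tx)+O(e^{-(4M+\delta)t})$. Here $\cK_1$ is the finite sum \eqref{eq:K1} of Green's functions of flat cones.
\end{enumerate}
\end{theorem}

The function $\cK$ is the critical value of a renormalized Donaldson functional. A critical value can be computed from an approximate solution with a quadratically small error, and this is how we gain the factor of two in the exponent. The approximate solution is built from a linear equation with a point source at each odd zero. An even zero is not a source, but its cone point scatters the field back. This explains the term $2\loe$ in \eqref{eq:M}.

The gluing of Painlev\'e III solutions comes from \cite{MSWW1} and is also used in \cite{HHL}. The identity for the scaling action in Lemma \ref{lem:forms} comes from Hitchin's moment map \cite{Hit87}; see \cite{Cao} for a recent application. In the physics literature, related potentials appear in \cite{AR,Luk}, and point sources are a standard way to compute forces between solitons \cite{Spe}. We do not use the convergence theorems of \cite{Fre,HHL,Moc1,Moc2}.

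We do not prove the full conjecture of Gaiotto, Moore and Neitzke, since the terms of order $e^{-8Mt}$ and beyond are not identified. Outside cases (i) and (ii), the terms of $\cK_1$ may cancel, and we claim no lower bound there.

\section{Higgs bundles on the closed strata}
Until Section \ref{ss:even}, the partition $\bp$ has an odd part. We write $Z$ for the set of zeros of $q$ and $\Zo$ for those of odd order.

\subsection{The limiting configuration}
We recall some facts from \cite{Horn,MS} and \cite[\S\S2--3]{HHL}. Let $\pi:\tS\to\Sigma$ be the normalized spectral curve, which is a connected double cover branched over $\Zo$. Let $\lambda$ be its holomorphic one-form with $\lambda^2=\pi^*q$. The points of $\Mp$ over $q$ are the direct images $\pi_*(\mathcal L,\lambda)$ of line bundles with $\det\pi_*\mathcal L$ trivial. They are stable and form a torsor under the Prym variety, which is connected.

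Away from the ramification points $\mathcal L$ has a flat metric, unique up to a constant, with the following behavior. At a ramification point with coordinate $y$, a local frame has squared norm comparable to $|y|^{-1}$. The direct image of this metric, normalized to have determinant one, is the limiting metric $h_\infty$. It is flat and makes $\varphi$ normal. Near an even zero it is smooth, and $\mathcal E$ is the orthogonal sum of two eigenline bundles. Near a zero $p$ of order $m=2k+1$ there are a coordinate $z$ and a holomorphic frame in which
\begin{equation}\label{eq:local}
q=z^m\,dz^2,\qquad \varphi=z^k\begin{pmatrix}0&1\\ z&0\end{pmatrix}dz,\qquad h_\infty=\diag(|z|^{1/2},|z|^{-1/2}).
\end{equation}
We put $e_p=\diag(1,-1)$ in this frame.

\subsection{The flat metric}\label{ss:flat}
Lengths, gradients and the area form $dA$ refer to $|q|$. A zero of order $m$ is a cone point of angle $(m+2)\pi$. We write $r$ for the distance to the odd zero under discussion. The universal cover $\widetilde\Sigma$ is $\mathrm{CAT}(0)$, so its geodesics are unique and its metric balls are convex.

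A geodesic between two odd zeros of $\widetilde\Sigma$ is a chain of saddle connections. If the chain has more than one link, then its first and last links each have length at least $M/2$. Hence distinct odd zeros of $\widetilde\Sigma$ are at distance at least $M$. It follows that the open discs $B(p,M/2)\subset\Sigma$, $p\in\Zo$, are disjoint embedded cones containing no other zero. The largest radius with this property is $M/2$, and $M$ is continuous on each stratum.

Let $N$ be the bundle of $h_\infty$-Hermitian endomorphisms which anticommute with $\varphi$, with inner product $\langle\xi,\xi'\rangle=\frac12\Tr(\xi\xi')$. It is a flat Euclidean plane bundle. It extends over the even zeros, so it is defined on $\Sigma\setminus\Zo$. Near $p\in\Zo$, the endomorphism $e_p$ is a parallel unit section of $N$.

For a path $\gamma$ from $p\in\Zo$ to $p'\in\Zo$, let $\theta_\gamma$ be the angle between $e_{p'}$ and the parallel transport of $e_p$. Only $\cos\theta_\gamma$ will be used. The bundle $N$ is locally the bundle of homomorphisms from one eigenline to the other. So twisting $\mathcal L$ by a flat bundle in the Prym variety adds to $\theta_\gamma$, up to sign, the holonomy angle of that bundle along the closed lift of $\gamma$.

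\subsection{Families}\label{ss:families}
The space $\Mp$ may be singular, so we let the curve vary. Over Teichm\"uller space, the quadratic differentials of type $\bp$ form a complex manifold \cite{Veech}. Let $\hM$ be the holomorphic family of Prym torsors over this manifold. Then $\Mp$ is the fiber of $\hM$ over the point $\Sigma$ of Teichm\"uller space. We define $T_x\Mp$ to be the kernel of the differential of the projection from $\hM$ to Teichm\"uller space. It contains the velocity of every curve in $\Mp$, whether or not $x$ is a smooth point. A function on $\Mp$ is called smooth if it is the restriction of a smooth function on $\hM$.

Let $U\subset\hM$ be a small ball about $x_0$. The coordinates in which $q_x=z^m\,dz^2$ can be chosen smoothly in $x$. We can therefore trivialize the family of surfaces over $U$ so that $q_x$ is independent of $x$ near $Z$. This also identifies the spectral curves.

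The flat unitary bundle $\mathcal L_x$ is then $\mathcal L_{x_0}$ with its connection changed by $i\alpha_x$, where $\alpha_x$ is a real closed anti-invariant one-form. We choose $\alpha_x$ smooth in $x$ and zero near $\pi^{-1}(Z)$. In this way all the Higgs bundles live on one smooth bundle $E$, with the following property:
\begin{equation}\label{eq:triv}
\text{$h_\infty$ is independent of $x$, and so is $(\bar\partial_x,\varphi_x)$ near $Z$.}
\end{equation}

\subsection{The two metrics}
For a Hermitian metric $h$ of determinant one put $\bF_t(h)=F_h+t^2[\varphi,\varphi_h^\dagger]$. The harmonic metric $h_{x,t}$ is the unique solution of $\bF_t(h)=0$ \cite{Hit87}. For endomorphism-valued one-forms we use the norm
\[
\|b\|^2=2i\int\Tr\big(b^{1,0}\wedge(b^{1,0})^\dagger-b^{0,1}\wedge(b^{0,1})^\dagger\big).
\]
As in \cite{HHL}, $\gH$ is this norm on harmonic representatives.

Let $v\in T_x\Mp$. The derivative of $[\lambda]\in H^1(\tS,\mathbb C)$ along $v$ is represented by the holomorphic form $\nu=\pi^*\dot q/2\lambda$. The derivative of $[i\alpha]$ is represented by $\tau-\bar\tau$ with $\tau$ antiholomorphic. Both $\nu$ and $\tau$ are complex linear in $v$, because the Gauss--Manin leaves $\{\alpha=\mathrm{const}\}$ are complex submanifolds. The semi-flat metric of \cite[\S7]{HHL} is
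\[
\gsf(v,v)=\|\nu\|^2+\|\tau\|^2,
\]
with norms taken on $\tS$. Write $t^*$ for pullback by $x\mapsto tx$. Then $t^*\gsf=t^2\|\nu\|^2+\|\tau\|^2$. Finally put
\[
\mu(x)=\|\varphi\|^2_{h_{x,1}},\qquad \musf(x)=\|\lambda\|^2=8\int_\Sigma dA.
\]

\begin{lemma}\label{lem:forms}
Let $v\in T_x\Mp$.
\begin{enumerate}
\item[(a)] Let $\nabla=\nabla_h+\varphi+\varphi_h^\dagger$ be the flat connection of the harmonic metric, and let $a=i\alpha+2\re\lambda$. In the trivialization above,
\[
\gH(v,v)=-\re\int_\Sigma\Tr(\partial_v\nabla\wedge\partial_{iv}\nabla),\qquad
\gsf(v,v)=-\re\int_{\tS}\partial_va\wedge\partial_{iv}a.
\]
\item[(b)] On $T_x\Mp$ we have $t\partial_t\,t^*(\gH-\gsf)=2\,\ddb\,t^*(\mu-\musf)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both integrals are cup products of cohomology classes; the first is Goldman's form \cite{Gol}. So they do not depend on the trivialization, and we may use harmonic representatives. If $v$ is represented by $b^{0,1}+b^{1,0}$, then $\partial_v\nabla$ is represented by $b^{0,1}-(b^{0,1})^\dagger+b^{1,0}+(b^{1,0})^\dagger$. Replacing $b$ by $ib$ and expanding gives the first formula. The second is the same computation in rank one.

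(b) By \cite{Hit87}, $\mu$ is a multiple of the moment map of the circle action on $\MM$. In our normalization, the generator of $x\mapsto tx$ is $\frac12\operatorname{grad}\mu$. The Lie derivative of $\gH$ along it is therefore the Hessian of $\mu$. As the vector field is holomorphic, this Hessian is Hermitian, so it equals $2\,\ddb\mu$.

The function $\mu$ is smooth on the relative moduli space of stable Higgs bundles over Teichm\"uller space \cite{Sim94}. Both $\MM$ and $\hM$ map holomorphically to this complex manifold. The value $\ddb\mu(v,v)$ depends only on the tangent vector, so it may be computed in either of them.

Finally, $\musf$ is a constant Hermitian form evaluated on the holomorphic function $[\lambda]$. Hence $\ddb\musf(v,v)=\|\nu\|^2$, which gives the semi-flat half of the identity.
\end{proof}

\section{Exponential convergence in families}
\subsection{Model solutions}
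Let $\xi$ be a section of $N$. Locally $q=d\zeta^2$ and $\varphi=J\,d\zeta$, where $J$ is parallel, $J^2=1$ and $J\xi=-\xi J$. In a flat unitary frame the metric $h_\infty e^\xi$ has matrix $H=e^\xi$, and
\begin{equation}\label{eq:F}
\bF_t(h_\infty e^\xi)=\big(-\partial_{\bar\zeta}(H^{-1}\partial_\zeta H)+t^2(H^2-H^{-2})\big)\,d\zeta\wedge d\bar\zeta .
\end{equation}
For $\xi=\psi e_p$, the Hitchin equation becomes $\Delta\psi=8t^2\sinh2\psi$.

We use the following theorem of McCoy, Tracy and Wu \cite{MTW}; see also \cite{Wid}. For $0<\sigma<1$, the equation $\Psi''+\Psi'/\rho=\frac12\sinh2\Psi$ has a smooth solution $\Psi_\sigma$ on $(0,\infty)$ with
\[
\Psi_\sigma=-\sigma\log\rho+O(1)\quad(\rho\to0),\qquad
\Psi_\sigma\sim\frac2\pi\sin\Big(\frac{\pi\sigma}2\Big)K_0(\rho)\quad(\rho\to\infty).
\]
For $p\in\Zo$ put
\[
\sigma_p=\frac1{m_p+2},\qquad \psi_p=\Psi_{\sigma_p}(4tr),\qquad k_p=c_pK_0(4tr).
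\]
The nonlinear term is cubic, so variation of constants gives
\begin{equation}\label{eq:tail}
\psi_p-k_p=O(e^{-12tr})\qquad(tr\ge1).
\end{equation}
The derivatives satisfy the same bound up to powers of $t$.

In the coordinate of \eqref{eq:local} we have $r=2\sigma_p|z|^{1/(2\sigma_p)}$. So $\psi_p+\frac12\log|z|$ is bounded near $p$, and it is smooth by elliptic regularity. Up to the constant $-\sigma_p\log t$, it is a fixed smooth function of $t^{2\sigma_p}z$. Thus $h_\infty e^{\psi_pe_p}$ is a smooth solution near $p$. Each $C^j$ norm of this metric and of its inverse is bounded by a power of $t$.

\subsection{The approximate solution}
Choose $r_0>0$ so small that the discs $B(p,3r_0)$, $p\in\Zo$, lie in the neighborhood of $Z$ from \eqref{eq:triv}. Let $\chi_0(r)$ be a cutoff equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$. Set
\[
\xi^0_t=\sum_{p\in\Zo}\chi_0\psi_pe_p,\qquad h^0_t=h_\infty e^{\xi^0_t}.
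\]
Both $h^0_t$ and $\bF_t(h_t^0)$ are independent of $x\in U$. Moreover, $\bF_t(h^0_t)=O(e^{-ct})$ in every $C^j$ for some $c>0$.

Let $A=\{r_0\le r\le2r_0\}$ be an annulus about one odd zero, and let $D''=\bar\partial_x+t\operatorname{ad}\varphi_x$. Norms $\|\cdot\|_{L^2}$ refer to a fixed smooth metric on $\Sigma$.

\begin{lemma}\label{lem:poincare}
There is a constant $C$ with the following property. Let $x\in U$ and $t\ge1$, and let $h$ be a smooth metric on $E$ with $\|h-h_\infty\|_{C^1(A)}\le1/C$. Then every trace-free $h$-Hermitian endomorphism $s$ satisfies $\|s\|^2_{L^2,h}\le C\|D''s\|_h^2$.
\end{lemma}
\begin{proof}
Since $s$ is Hermitian, $\|D''s\|^2_h$ controls $\|\nabla_hs\|_h^2+\|[\varphi,s]\|_h^2$. A trace-free $h_\infty$-parallel endomorphism on $A$ which commutes with $\varphi$ is a constant multiple of $J$. It vanishes, because $J$ changes sign around $A$. By Rellich's theorem,
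\[
\|s\|^2_{L^2(A)}\le C\big(\|\nabla_{h_\infty}s\|^2_{L^2(A)}+\|[\varphi,s]\|^2_{L^2(A)}\big).
\]
This inequality persists when $h_\infty$ is replaced by a $C^1$-close metric. Now apply the scalar inequality $\|f\|^2_{L^2(\Sigma)}\le C(\|df\|^2_{L^2(\Sigma)}+\|f\|^2_{L^2(A)})$ to $f=|s|_h$, and use Kato's inequality.
\end{proof}

\subsection{Exponential convergence}
\begin{proposition}\label{prop:conv}
Write $h_{x,t}=h^0_te^{s_{x,t}}$. Then $s_{x,t}$ is exponentially small in $C^j(U\times\Sigma)$ for every $j$.
\end{proposition}
\begin{proof}
Call a quantity tame if it is bounded by a power of $t$. Fix an area form $\mathrm{vol}$ on $\Sigma$. On trace-free $h_t^0$-Hermitian endomorphisms consider the operator
\[
\mathcal N(s)=2i\,e^{s/2}\,\bF_t(h^0_te^s)\,e^{-s/2}/\mathrm{vol}.
\]
Its coefficients are tame in every $C^j(U\times\Sigma)$. Its linearization $\mathcal N'$ at $0$ is elliptic, with scalar principal symbol independent of $t$, and $\int\Tr(s\,\mathcal N's)\,\mathrm{vol}=\|D''s\|^2$. By Lemma \ref{lem:poincare} and elliptic estimates, $\mathcal N'$ has an inverse $H^j\to H^{j+2}$ of tame norm.

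For $j\ge2$, the second derivative of $\mathcal N:H^{j+2}\to H^j$ is tame on the unit ball, while $\mathcal N(0)=O(e^{-ct})$. The contraction principle gives an exponentially small zero of $\mathcal N$. It is $s_{x,t}$, by uniqueness of the harmonic metric.

The linearization at this zero is an exponentially small perturbation of $\mathcal N'$, so it also has a tame inverse. Differentiate $\mathcal N(s_{x,t})=0$ in $x$. Since $\mathcal N(0)$ is independent of $x$, each term not involving the top $x$-derivative of $s_{x,t}$ contains a lower $x$-derivative of $s_{x,t}$ as a factor. The claim follows by induction.
\end{proof}

\begin{corollary}\label{cor:limit}
On $T_{x}\Mp$ we have $t^*(\gH-\gsf)\to0$ as $t\to\infty$.
\end{corollary}
\begin{proof}
Put $\nabla^0=\nabla_{h^0_t}+t(\varphi+\varphi^\dagger_{h^0_t})$. By Proposition \ref{prop:conv}, the flat connection of $tx$ differs from $\nabla^0$ by a term which is exponentially small in $C^1(U\times\Sigma)$. By \eqref{eq:triv}, $\partial_v\nabla^0$ vanishes near $Z$, and in particular on the support of $\xi^0_t$. Elsewhere it is the direct image of multiplication by $\partial_v(i\alpha+2t\re\lambda)$. By Lemma \ref{lem:forms}(a),
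\[
-\re\int_\Sigma\Tr(\partial_v\nabla^0\wedge\partial_{iv}\nabla^0)=t^*\gsf(v,v).
\]
By the same lemma, the left side differs from $t^*\gH(v,v)$ by an exponentially small amount.
\end{proof}

\section{The K\"ahler potential}
\subsection{The renormalized Donaldson functional}
For smooth metrics $h_0,h_1$ of determinant one, joined by a path $h_a$, put
\[
\cD_t(h_0,h_1)=\int_0^1 2i\int_\Sigma\Tr\big(h_a^{-1}\dot h_a\,\bF_t(h_a)\big)\,da.
\]
We use three standard facts \cite{Don}, \cite[\S5]{Sim88}. The integral is independent of the path. It equals $\cD_0(h_0,h_1)+t^2(\|\varphi\|^2_{h_1}-\|\varphi\|^2_{h_0})$. Along $h_a=h_0e^{as}$, the second derivative of $\cD_t(h_0,h_a)$ is $\|D''s\|^2_{h_a}$.

\begin{definition}
A smooth section $\xi$ of $N$ is \emph{admissible} if near each $p\in\Zo$ it has the form $\xi_pe_p$, with $\xi_p+\frac12\log|z|$ smooth. Then $h_\infty e^\xi$ is a smooth metric on $E$.
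\end{definition}

With $H=e^\xi$ and $\zeta=\zeta_1+i\zeta_2$, put
\[
L_t(\xi)=\frac12\sum_{j=1}^2\Tr\big((H^{-1}\partial_{\zeta_j}H)^2\big)+8t^2(\cosh2|\xi|-1).
\]
For admissible $\xi$ define
\begin{equation}\label{eq:A}
\cA_t(\xi)=\lim_{\rho\to0}\Big(\int_{\Sigma\setminus\bigcup B(p,\rho)}L_t(\xi)\,dA-\sum_{p\in\Zo}\big(2\pi\bar\xi_p(\rho)+\pi\sigma_p\log(t\rho)+C_p\big)\Big).
\end{equation}
Here $\bar\xi_p(\rho)$ is the mean of $\xi_p$ on the circle $r=\rho$. The limit exists because $\xi_p+\sigma_p\log r$ is smooth in $z$ and the cone angle is $\pi/\sigma_p$. The constant $C_p$ is chosen so that the same expression vanishes for $\psi_pe_p$ on the infinite cone. By scaling, it depends only on $m_p$.

\begin{lemma}\label{lem:action}
For admissible $\xi,\xi'$ we have $\cD_t(h_\infty e^{\xi'},h_\infty e^\xi)=\cA_t(\xi)-\cA_t(\xi')$.
\end{lemma}
\begin{proof}
Admissible sections form an affine space, so it suffices to compare first variations. Put $s=H^{-1}\dot H$ and $a_j=H^{-1}\partial_{\zeta_j}H$. Then
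\[
4\,\partial_{\bar\zeta}(H^{-1}\partial_\zeta H)=\partial_{\zeta_1}a_1+\partial_{\zeta_2}a_2+i[a_1,a_2].
\]
The term $\Tr(s[a_1,a_2])$ is an alternating three-form evaluated on three vectors tangent to the surface $\exp(N)$, so it vanishes. By \eqref{eq:F}, the density $2i\Tr(s\,\bF_t)$ is therefore
\[
\Big(-\sum_j\Tr(s\,\partial_{\zeta_j}a_j)+8t^2\frac{d}{da}\cosh2|\xi|\Big)dA,
\]
where $a$ is the parameter of the variation. After an integration by parts, this is the variation of $L_t\,dA$. The boundary term in the variation of $\int L_t\,dA$ is $-2\oint_{r=\rho}\dot\xi_p\,\partial_r\xi_p$, which tends to $2\pi\dot\xi_p(p)$. It cancels the variation of $-2\pi\bar\xi_p(\rho)$.
\end{proof}

We can now define
\begin{equation}\label{eq:K}
\cK(tx)=\cA_t(\xi)+\cD_t(h_\infty e^\xi,h_{x,t}).
\end{equation}
By Lemma \ref{lem:action}, this is independent of the admissible section $\xi$. By scaling, it depends only on the point $tx\in\hM$.

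\begin{proposition}\label{prop:potential}
The function $\cK$ is smooth, and $\gH-\gsf=\ddb\cK$ on $\Mp$. As $t\to\infty$, $t^*\cK$ is exponentially small in $C^j(U)$ for every $j$.
\end{proposition}
\begin{proof}
Take $\xi=\xi^0_t$ in \eqref{eq:K}. By the choice of $C_p$, $\cA_t(\xi^0_t)$ is the sum over $p$ of the integrals of $L_t(\chi_0\psi_pe_p)-L_t(\psi_pe_p)$ over the part $r\ge r_0/2$ of the infinite cone. It is independent of $x$ and exponentially small. The second term of \eqref{eq:K} is exponentially small in $C^j(U)$ by Proposition \ref{prop:conv}.

Next fix an admissible $\xi$ independent of $t$, and put $h'=h_\infty e^\xi$. We have $\|\varphi\|^2_{h'}=8\int\cosh2|\xi|\,dA$, and $h_{x,t}$ is a critical point of $\cD_t(h',\cdot)$. Hence
\begin{align*}
t\partial_t\cA_t(\xi)&=2t^2\|\varphi\|^2_{h'}-2\musf(tx)-\pi\textstyle\sum_p\sigma_p,\\
t\partial_t\cD_t(h',h_{x,t})&=2\mu(tx)-2t^2\|\varphi\|_{h'}^2 .
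\end{align*}
Adding these gives
\[
t\partial_t\,t^*\cK=2\,t^*(\mu-\musf)-\pi\sum_p\sigma_p .
\]
In particular $\cK$ is smooth on all of $\hM$. By Lemma \ref{lem:forms}(b), the form $t^*(\gH-\gsf-\ddb\cK)$ on $T_x\Mp$ is independent of $t$. It tends to zero by Corollary \ref{cor:limit}, so it vanishes.
\end{proof}

\subsection{The quadratic error estimate}
\begin{lemma}\label{lem:quadratic}
Let $t$ be large, and let $\xi$ be admissible and sufficiently small in $C^1(A)$. Put $h'=h_\infty e^\xi$. Then
\[
0\le\cA_t(\xi)-\cK(tx)\le C\|\bF_t(h')\|^2_{L^2,h'} .
\]
\end{lemma}
\begin{proof}
Write $h'=h_{x,t}e^s$ and $f(a)=\cD_t(h_{x,t},h_{x,t}e^{as})$. Then $f(0)=f'(0)=0$ and $f(1)=\cA_t(\xi)-\cK(tx)$. The pointwise norm of $s$ is the same for all metrics on this path, and all of them are $C^1$-close to $h_\infty$ on $A$. Lemma \ref{lem:poincare} gives $f''\ge\|s\|^2_{L^2}/C$. Therefore
\[
\|s\|_{L^2}^2/C\le f'(1)\le C\|s\|_{L^2}\|\bF_t(h')\|_{L^2,h'} .
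\]
Thus $f'(1)\le C\|\bF_t(h')\|^2_{L^2,h'}$. By convexity, $0\le f(1)\le f'(1)$.
\end{proof}

\section{Reduction to a linear equation}
In this section and the next, $M$ is the threshold at $x_0$. Fix a small $\ep>0$. Shrink $U$ so that distances in $\widetilde\Sigma$ of size at most $3M$ vary by less than $\ep/10$ on $U$. We write $f\lesssim f'$ if
\[
|f|\le C_\ep\,e^{C\ep t}f'\qquad\text{for all $x\in U$ and all large $t$},
\]
where $C$ is an absolute constant. This notation absorbs powers of $t$. Put $R=M/2-\ep$ and $B_p=B(p,R)$ for $p\in\Zo$.

\subsection{The linear equation}
Let $P=\nabla^*\nabla+16t^2$ act on sections of $N$. The linearization of \eqref{eq:F} at $\xi=0$ is $\frac14P\xi\,d\zeta\wedge d\bar\zeta$.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item[(a)] If $f$ is smooth and supported away from $Z$, then $P\eta=f$ has a unique bounded solution, and $16t^2\sup|\eta|\le\sup|f|$.
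\item[(b)] Let $\eta$ be a bounded solution of $P\eta=0$ on a punctured cone disc of radius $\rho$ and any angle. At distance $r$ from the center,
\[
|\eta|\le\frac{I_0(4tr)}{I_0(4t\rho)}\sup|\eta|\le C(1+t\rho)^{1/2}e^{-4t(\rho-r)}\sup|\eta| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Kato's inequality gives $(-\Delta+16t^2)|\eta|\le|P\eta|$. It holds across the cone points because $\eta$ is bounded. Both estimates, and uniqueness, follow from the maximum principle. Existence follows by solving Dirichlet problems on an exhaustion.
\end{proof}

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le R-\ep$ and to $0$ near $r\ge R$. Put $f_0=\sum_p\chi k_pe_p$. On $\Sigma\setminus\Zo$, the section $Pf_0$ is supported where $\chi$ is not constant, and $Pf_0\lesssim e^{-2Mt}$. By Lemma \ref{lem:max}(a), there is a unique section $u$ of $N$ such that
\[
Pu=0\ \text{ on }\Sigma\setminus\Zo,\qquad w_p:=u-k_pe_p\ \text{ is bounded near each }p\in\Zo .
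\]
The two parts of the lemma give
\begin{equation}\label{eq:u}
u-f_0\lesssim e^{-2Mt}\ \text{ on }\Sigma,\qquad w_p\lesssim e^{-4t(M-r)}\ \text{ on }B_p .
\end{equation}
Interior elliptic estimates lose only powers of $t$. So all our bounds on solutions also hold for their derivatives, at distance at least $\ep/2$ from $\Zo$. Near an even zero we take derivatives in a smooth coordinate $z$, in which the equation reads $\Delta_zu=16t^2|z|^mu$.

Write $w_p^e=\langle w_p,e_p\rangle$ and define the flux
\begin{equation}\label{eq:I}
\cI=\sum_{p\in\Zo}\oint_{\partial B_p}\big(k_p\,\partial_rw_p^e-w_p^e\,\partial_rk_p\big).
\end{equation}
By Green's formula, the integrals do not change when the circles are shrunk.

\subsection{The potential as a flux}
\begin{proposition}\label{prop:flux}
We have $\cK(tx)+\cI\lesssim e^{-8Mt}$.
\end{proposition}
\begin{proof}
Let $\beta(r)$ be a cutoff equal to $0$ for $r\le\ep$ and to $1$ for $r\ge2\ep$. Define $\xi=u$ outside the discs $B_p$. On $B_p$ define
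\[
\xi=\psi_pe_p+\eta_p,\qquad \eta_p=\beta w_p+(1-\chi)(k_p-\psi_p)e_p .
\]
The two definitions agree near $\partial B_p$, and $\xi$ is admissible. By \eqref{eq:tail} and \eqref{eq:u}, on $\ep\le r\le R$ we have
\begin{equation}\label{eq:eta}
\psi_p\lesssim e^{-4tr},\qquad \eta_p\lesssim e^{-4t(M-r)},
\end{equation}
and likewise for derivatives. The section $P\eta_p$ is supported in two annuli. On $\ep\le r\le2\ep$ it is $\lesssim e^{-4Mt}$, and on $R-\ep\le r\le R$ it is $\lesssim e^{-6Mt}$. Hence
\begin{equation}\label{eq:Peta}
P\eta_p\lesssim e^{-4Mt},\qquad \langle\eta_p,P\eta_p\rangle\lesssim e^{-8Mt}.
\end{equation}

\emph{The error in the Hitchin equation.} By \eqref{eq:F}, $\bF_t(h_\infty e^\xi)$ is the sum of $\frac14P\xi\,d\zeta\wedge d\bar\zeta$ and a function of the $2$-jet of $\xi$ which vanishes to second order. Outside the discs it is therefore $\lesssim e^{-4Mt}$, by \eqref{eq:u}. For $r\le\ep$ it vanishes. On the rest of $B_p$ we use that $\psi_pe_p$ is an exact solution. There the error is bounded by $|P\eta_p|+(|\psi_p|+|\eta_p|)|\eta_p|$, up to powers of $t$ and with derivatives included in the norms. By \eqref{eq:eta} and \eqref{eq:Peta}, this is $\lesssim e^{-4Mt}$.

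Write $\equiv$ for equality up to a term $\lesssim e^{-8Mt}$. Lemma \ref{lem:quadratic} now gives $\cK(tx)\equiv\cA_t(\xi)$.

\emph{The action.} The function $L_t$ is invariant under the orthogonal group of $N$. In particular it is even, so
\[
L_t(\xi)=|\nabla\xi|^2+16t^2|\xi|^2+L^{(4)}(\xi),
\]
where $L^{(4)}$ is a function of the $1$-jet of $\xi$ which vanishes to fourth order. Outside the discs $L^{(4)}(u)\equiv0$. Since $Pu=0$, this region contributes
\begin{equation}\label{eq:outside}
-\sum_p\oint_{\partial B_p}\langle u,\partial_ru\rangle .
\end{equation}

On $B_p$ we drop the index $p$ and expand in $\eta$. This gives
\[
L_t(\psi e+\eta)=L_t(\psi e)+\big(2\nabla\psi\cdot\nabla\eta^e+16t^2\eta^e\sinh2\psi\big)+\big(|\nabla\eta|^2+16t^2|\eta|^2\big)+\text{remainder},
\]
where $\eta^e=\langle\eta,e\rangle$. The remainder is the second-order Taylor remainder of $L^{(4)}$. Up to powers of $t$ it is bounded by $(|\psi|^2+|\eta|^2)|\eta|^2$, which is $\equiv0$ by \eqref{eq:eta}. On $\partial B_p$, the quantities $k$ and $w$ are $\lesssim e^{-2Mt}$, while $\psi-k$ and $\eta-w$ are $\lesssim e^{-6Mt}$. We evaluate the three main terms in turn.

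By the choice of $C_p$, the first term together with the counterterms in \eqref{eq:A} equals minus the integral of $L_t(\psi e)$ over the part $r\ge R$ of the infinite cone. By \eqref{eq:tail}, this is
\[
\equiv-\int_{r\ge R}\big(|\nabla k|^2+16t^2k^2\big)dA=\oint_{\partial B_p}k\,\partial_rk .
\]
Since $\Delta\psi=8t^2\sinh2\psi$ and $\eta$ vanishes near $p$, the second term integrates to
\[
2\oint_{\partial B_p}\eta^e\,\partial_r\psi\equiv2\oint_{\partial B_p}w^e\,\partial_rk .
\]
By \eqref{eq:Peta}, the third term integrates to
\[
\int_{B_p}\langle\eta,P\eta\rangle\,dA+\oint_{\partial B_p}\langle\eta,\partial_r\eta\rangle\equiv\oint_{\partial B_p}\langle w,\partial_rw\rangle .
\]
Add these three expressions to \eqref{eq:outside} and substitute $u=ke+w$. The terms quadratic in $k$ cancel, and so do the terms quadratic in $w$. What remains is $\sum_p\oint(w^e\partial_rk-k\,\partial_rw^e)=-\cI$.
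\end{proof}

\section{Saddle connections and diffraction}
\subsection{Strata without even zeros}
\begin{proposition}\label{prop:odd}
If all parts of $\bp$ are odd, then
\[
\cI-4\pi\sum_{\gamma\in\Gamma}c_pc_{p'}K_0(4t\ell_\gamma)\cos\theta_\gamma\lesssim e^{-8Mt}.
\]
\end{proposition}
\begin{proof}
For each zero $p$ of $\widetilde\Sigma$, the disc $D_p=B(p,M-\ep)$ is a cone containing no other zero. Let $f_p$ be $k_p$ multiplied by a radial cutoff which is supported in $D_p$ and equals $1$ for $r\le M-2\ep$. The locally finite sum $f=\sum_pf_pe_p$ descends to $\Sigma$, and it equals $k_pe_p$ near each zero.

Away from $p$, the function $E_p=(-\Delta+16t^2)f_p$ is supported in the cutoff annulus. There both $E_p$ and $f_p$ are $\lesssim e^{-4Mt}$. Lemma \ref{lem:max}(a) gives $u-f\lesssim e^{-4Mt}$. Near $p$ we have $u-f=w_p$. So Green's formula for $u$ and $u-f$, on the complement of small discs about the zeros, gives
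\[
\cI=-\int_\Sigma\langle Pf,u\rangle\,dA\equiv-\int_\Sigma\langle Pf,f\rangle\,dA=-\sum_{p,p'}\int_{D_p\cap D_{p'}}E_pf_{p'}\langle e_p,e_{p'}\rangle\,dA .
\]
Here $p$ runs over one lift of each zero and $p'$ over all zeros of $\widetilde\Sigma$. The terms with $p=p'$ are $\equiv0$.

Suppose that $p\ne p'$ and that the two discs meet. The distance from $p$ to $p'$ is then less than $2M-2\ep$. So the geodesic between them is a single saddle connection $\gamma$, which belongs to $\Gamma$. The set $D_p\cap D_{p'}$ is convex and contains no zero. Developing along $\gamma$ identifies it with the intersection of two Euclidean discs whose centers are $\ell_\gamma$ apart. On it we have $\langle e_p,e_{p'}\rangle=\cos\theta_\gamma$.

We may therefore compute the integral in the plane. Replacing $f_{p'}$ by $k_{p'}$ changes it by $\lesssim e^{-8Mt}$. In the plane $(-\Delta+16t^2)f_p=2\pi c_p\delta_p+E_p$, and $k_{p'}$ solves the homogeneous equation on the support of $f_p$. Hence
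\[
\int_{\mathbb R^2}E_pk_{p'}\,dA=-2\pi c_pk_{p'}(p)=-2\pi c_pc_{p'}K_0(4t\ell_\gamma).
\]
Each unoriented saddle connection occurs twice. Those $\gamma\in\Gamma$ for which the discs do not meet satisfy $K_0(4t\ell_\gamma)\equiv0$.
\end{proof}

\subsection{The Green's function of a cone}
Consider the infinite cone of angle $\Theta\ge2\pi$, and put $\kappa=2\pi/\Theta$. Let $G_\Theta$ be the Green's function of $-\Delta+1$, normalized to have the singularity of $K_0$. Take two points at distances $a,b$ from the apex, with angle $\phi\in[0,\Theta/2]$ between them. For $\phi\ne\pi$, the classical Sommerfeld--Carslaw formula \cite{Car} reads
\begin{multline}\label{eq:cone}
G_\Theta(a,b,\phi)=\mathbf 1_{\phi<\pi}\,K_0\Big(\sqrt{a^2+b^2-2ab\cos\phi}\Big)\\
-\frac1\Theta\int_0^\infty K_0\Big(\sqrt{a^2+b^2+2ab\cosh s}\Big)\sum_\pm\frac{\sin\kappa(\pi\pm\phi)}{\cosh\kappa s-\cos\kappa(\pi\pm\phi)}\,ds .
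\end{multline}
It can be obtained by inserting Schl\"afli's integral for $I_{\kappa|n|}$ into the Fourier series of the heat kernel and taking a Laplace transform. The sum of the two terms extends smoothly across $\phi=\pi$. For two equal points, we let $G_\Theta(a,a,0)$ denote the second term alone. This is the regular part of the Green's function.

For $0<\omega<2\pi$ we have $\int_0^\infty\sin\omega\,(\cosh s-\cos\omega)^{-1}ds=\pi-\omega$. Therefore
\begin{equation}\label{eq:conebound}
\text{the second term of \eqref{eq:cone} has modulus at most }K_0(a+b).
\end{equation}

\subsection{General strata}
At $x_0$, call a geodesic segment of length $M/2$ which starts at an odd zero a \emph{leg}. Its endpoint $y$ is a \emph{contact point} if $y$ is an even zero or if a second leg ends at $y$.

Two legs ending at $y$ lift to a path of length $M$ between distinct odd zeros of $\widetilde\Sigma$. This path is a geodesic, so the legs make an angle of at least $\pi$. In particular, a contact point which is not a zero is the midpoint of a saddle connection of length $M$ and has exactly two legs. There are finitely many contact points, and there is at least one.

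For $x\in U$ we continue $y$ as the same even zero, or as the midpoint of the same saddle connection. Let $\Theta_y$ be the cone angle at $y$. For a leg $\gamma$ from $p$ to $y$, let $\ell_\gamma$ be its length and put $c_\gamma=c_p$. Let $e_\gamma\in N_y$ be the parallel transport of $e_p$ along $\gamma$. Let $\phi_{\gamma\gamma'}$ be the angle between two legs at $y$. Define
\begin{equation}\label{eq:K1}
\cK_1(tx)=-2\pi\sum_y\ \sum_{\gamma,\gamma'\text{ ending at }y}c_\gamma c_{\gamma'}\langle e_\gamma,e_{\gamma'}\rangle\,G_{\Theta_y}(4t\ell_\gamma,4t\ell_{\gamma'},\phi_{\gamma\gamma'}).
\end{equation}
The inner sum is over ordered pairs and includes $\gamma=\gamma'$. This is a smooth function of $x\in U$. The midpoint of a saddle connection $\gamma$ from $p$ to $p'$ contributes $-4\pi c_pc_{p'}K_0(4t\ell_\gamma)\cos\theta_\gamma$.

\begin{proposition}\label{prop:general}
There is $\delta_1>0$, depending only on $x_0$, such that
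\[
\cI+\cK_1(tx)\lesssim e^{-(4M+2\delta_1)t}.
\]
\end{proposition}
\begin{proof}
Let $C_y$ be the tangent cone at a contact point $y$. Each leg $\gamma$ determines a point $p_\gamma\in C_y$ at distance $\ell_\gamma$ from the apex. The discs $B_\gamma=B(p_\gamma,R)$ are Euclidean and disjoint.

Let $u_y$ be the decaying $N_y$-valued solution of $Pu_y=0$ on $C_y$ with singularity $k_\gamma e_\gamma$ at each $p_\gamma$, where $k_\gamma=c_\gamma K_0(4tr)$. It is a linear combination of Green's functions. Define $w_\gamma=u_y-k_\gamma e_\gamma$, and define the flux $\cI_y$ through the circles $\partial B_\gamma$ as in \eqref{eq:I}. Shrinking the circles gives
\[
\cI_y=2\pi\sum_\gamma c_\gamma\langle w_\gamma(p_\gamma),e_\gamma\rangle,\qquad\text{so}\qquad\sum_y\cI_y=-\cK_1(tx).
\]
The estimates \eqref{eq:u} hold on $C_y$ with the same proof.

Choose $\delta_0>0$, depending only on $x_0$, so small that the following holds. The balls $B(y,\delta_0)$ are disjoint, and each is isometric to the ball about the apex of $C_y$. Under this isometry, the parts of the discs $B_p$ in the ball correspond to the parts of the discs $B_\gamma$, together with their functions $r$ and sections $e$. We compare $\cI$ with $\sum_y\cI_y$ in two regions.

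\emph{Near a contact point.} On $B(y,\delta_0)$ the sections $f_0$ for $\Sigma$ and for $C_y$ coincide. So $u-u_y$ is a solution of $P(u-u_y)=0$, and it is $\lesssim e^{-2Mt}$ by \eqref{eq:u}. By Lemma \ref{lem:max}(b), it is $\lesssim e^{-(2M+2\delta_0)t}$ on $B(y,\delta_0/2)$. Thus $w_p-w_\gamma$ and its first derivatives satisfy this bound on the arcs of the circles inside $B(y,\delta_0/3)$.

\emph{Away from the contact points.} At $x_0$, the closed discs of radius $M/2$ touch each other, touch themselves, or meet an even zero only at contact points. By compactness there is $\delta_1\in(0,\delta_0)$, independent of small $\ep$, with the following property. Let $y'$ be a point of $\partial B_p$ outside the balls $B(y,\delta_0/3)$. Then $B(y',\delta_1)$ is a Euclidean disc on which $r$ extends as a Euclidean distance function, and it meets the discs only in the part of $B_p$ adjacent to $y'$.

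On this ball, $w_p=u-k_pe_p$ solves $Pw_p=0$ and is $\lesssim e^{-2Mt}$ by \eqref{eq:u}. By Lemma \ref{lem:max}(b), $w_p$ and its first derivatives are $\lesssim e^{-(2M+2\delta_1)t}$ at $y'$. After decreasing $\delta_1$, the same argument applies to $w_\gamma$ on $C_y$.

In the flux integrals, these errors are multiplied by $k$ or $\partial_rk$, which are $\lesssim e^{-2Mt}$. This proves the proposition.
\end{proof}

\section{Comparison of metrics}
\subsection{The expansion and the upper bound}
\begin{lemma}\label{lem:K1}
The function $t^*\cK_1$ is bounded in $C^j(U)$ for every $j$. On $T_{tx_0}\Mp$ we have $\ddb\cK_1=O(t^{-1/2}e^{-4Mt})$ with respect to $\gsf$.
\end{lemma}
\begin{proof}
A term of \eqref{eq:K1} is a smooth function of $x$ times the Green's function, or its regular part, evaluated at the points $4tp_\gamma$ and $4tp_{\gamma'}$ of $C_y$. At $x_0$ these points are at distance $2Mt$ from the apex. If they are distinct, they are at distance $4Mt$ from each other.

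Let the two points vary in unit balls about these positions. By \eqref{eq:cone} and \eqref{eq:conebound}, the function remains $O(K_0(4Mt))=O(t^{-1/2}e^{-4Mt})$. It solves $(-\Delta+1)G=0$ in each point. Hence all its derivatives in the two points satisfy the same bound. At other points of $U$ the same argument gives exponentially small bounds, which proves the first claim.

The points $p_\gamma$ depend only on the quadratic differential, and the map $x\mapsto q$ is holomorphic. So for $v\in T_{x_0}\Mp$, the first derivative of $4tp_\gamma$ along $v$ is $O(t\|\nu\|)$, and its $\ddb$ is $O(t\|\nu\|^2)$. The corresponding derivatives of $\langle e_\gamma,e_{\gamma'}\rangle$ are $O(\|\nu\|+\|\tau\|)$ and $O(\|\nu\|^2+\|\tau\|^2)$. Since $t^*\gsf=t^2\|\nu\|^2+\|\tau\|^2$, the chain rule gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
The identity $\gH-\gsf=\ddb\cK$ is Proposition \ref{prop:potential}. Taking $\ep$ small in Propositions \ref{prop:flux}, \ref{prop:odd} and \ref{prop:general} gives both expansions in $C^0(U)$.

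Let $f_t$ be the remainder in either expansion. It is bounded in $C^n(U)$ for every $n$. For $\cK$ this follows from Proposition \ref{prop:potential}. For the main terms it follows from Lemma \ref{lem:K1} and the decay of the derivatives of $K_0$. On a smaller ball,
\[
\|f_t\|_{C^j}\le C_n\|f_t\|_{C^0(U)}^{1-j/n}\|f_t\|_{C^n(U)}^{j/n}.
\]
Taking $n$ large gives the $C^j$ estimates, with an arbitrarily small loss in the exponent.
\end{proof}

For $t\ge1$ we have $t^*\gsf\ge\gsf$. So the case $j=2$ of Theorem \ref{thm:potential}(b) gives
\begin{equation}\label{eq:final}
\gH-\gsf=\ddb\cK_1+O\big(e^{-(4M+\delta)t}\big)\qquad\text{at }tx_0 .
\end{equation}
With Lemma \ref{lem:K1}, this proves the upper bound in Theorem \ref{thm:rate}. In the same way, Theorem \ref{thm:potential}(a) with $c_p=1/\pi$ gives the expansion in Theorem \ref{thm:regular}.

\subsection{Sharpness}
It remains to prove (i) and (ii) of Theorem \ref{thm:rate}. Case (i) includes the last assertion of Theorem \ref{thm:regular}, since there $\loe=\infty$ and there are $4g-4\ge4$ odd zeros.

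We evaluate \eqref{eq:final} on the velocity $X$ of the disc $b\mapsto e^btx_0$. Along this disc, lengths are multiplied by $e^{\re b}$ and all angles are constant. Hence
\begin{equation}\label{eq:radial}
\ddb\cK_1(X,X)=\tfrac14(t\partial_t)^2\cK_1(tx_0),\qquad\gsf(X,X)=t^2\musf(x_0).
\end{equation}

\begin{proof}[Proof of (i)]
Every contact point is the midpoint of a saddle connection, so
\[
\cK_1(tx_0)=-4\pi\,T(x_0)K_0(4Mt),\qquad T=\sum_{\gamma}c_pc_{p'}\cos\theta_\gamma .
\]
The sum runs over the saddle connections of length $M$ between odd zeros. We have $(\rho\partial_\rho)^2K_0=\rho^2K_0$. By \eqref{eq:final} and \eqref{eq:radial}, the difference of the metrics has order exactly $t^{-1/2}e^{-4Mt}$ whenever $T(x_0)\ne0$. By Section \ref{ss:flat}, $T$ is a trigonometric polynomial on the fiber, which is a connected torus. So it suffices to find one point of the fiber where $T\ne0$.

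Let $n$ be the number of odd zeros and let $V=\lfloor\operatorname{div}(q)/2\rfloor$, so that $\deg V=2g-2-n/2$. Choose a partition $\Zo=Z_+\sqcup Z_-$ with $|Z_-|\equiv n/2\pmod2$. There is then a line bundle $\Lambda$ with $\Lambda^2K_\Sigma\cong\mathcal O(V+Z_-)$. Consider
\[
\mathcal E=\Lambda\oplus\Lambda^{-1},\qquad\varphi=\begin{pmatrix}0&\varphi_-\\ \varphi_+&0\end{pmatrix},\qquad\operatorname{div}\varphi_\pm=V+Z_\pm,\qquad\varphi_+\varphi_-=q .
\]
This is a point of the fiber. Its limiting metric is diagonal, and $\diag(1,-1)$ is a global parallel section of $N$. By \eqref{eq:local}, $e_p=\epsilon_p\diag(1,-1)$, where $\epsilon_p=\pm1$ for $p\in Z_\pm$. Thus $T=\sum_\gamma c_pc_{p'}\epsilon_p\epsilon_{p'}$ at this point.

If $4$ divides $n$, take $Z_-=\varnothing$. Then $T>0$. On the regular locus this point lies on a Hitchin section, which also confirms that $\theta_\gamma=0$ there.

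Otherwise $n\ge6$, and the sign vectors available are those with $\prod_p\epsilon_p=-1$. On this set the function $1$ and the functions $\epsilon_p\epsilon_{p'}$, for unordered pairs $p\ne p'$, are orthogonal. Indeed, the product of two distinct ones is a nontrivial monomial of degree at most $4<n$. The coefficients of $T$ in these functions are non-negative and not all zero. So $T\ne0$ for some choice of signs.
\end{proof}

\begin{proof}[Proof of (ii)]
Every contact point is an even zero with a single leg. So $\cK_1$ is the sum of the terms $-2\pi c_\gamma^2G_{\Theta_y}(4t\ell_\gamma,4t\ell_\gamma,0)$. Here $\kappa=2\pi/\Theta_y\le1/2$, and
\[
-G_{\Theta_y}(a,a,0)=\frac\kappa\pi\int_0^\infty K_0\Big(2a\cosh\frac s2\Big)\frac{\sin\pi\kappa}{\cosh\kappa s-\cos\pi\kappa}\,ds\sim\frac\kappa2\cot\Big(\frac{\pi\kappa}2\Big)\frac{e^{-2a}}a
\]
as $a\to\infty$, by Laplace's method. Differentiating under the integral shows that the $j$th derivative in $a$ is asymptotic to $(-2)^j$ times the same expression.

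Let $m_y$ be the order of the zero $y$, so that $\kappa=2/(m_y+2)$. Taking $a=2Mt$ gives
\[
\cK_1(tx_0)\sim\frac{e^{-4Mt}}{Mt}\sum_y\frac{\pi c_\gamma^2}{m_y+2}\cot\frac\pi{m_y+2}.
\]
All terms are positive and independent of the point in the fiber. The chain rule in the proof of Lemma \ref{lem:K1} now gives the upper bound $O(t^{-1}e^{-4Mt})$. The matching lower bound follows from \eqref{eq:final} and \eqref{eq:radial}.
\end{proof}

\subsection{Partitions without odd parts}\label{ss:even}
Suppose that all zeros of $q$ have even order and that $q$ is not a square. Then $h_\infty$ is smooth and is the harmonic metric of $tx$ for every $t$. The connection $\nabla^0$ in the proof of Corollary \ref{cor:limit} is the flat connection itself, so $\gH=\gsf$ on $\Mp$. This agrees with the value $M=\infty$ given by \eqref{eq:M}. For $\MM^{2g-2}$ the equality is already recorded in \cite[\S7.4]{HHL}.

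\end{document}
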